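# Sparse projection pursuit in high dimensions: the exact set of spurious distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study projection pursuit under the null model in which the $n\times p$ data matrix has i.i.d. sub-Gaussian entries. The direction is a unit vector that is $s$-sparse in the $\ell^q$ sense, $0\le q\le 1$, and it may depend on the data. The question is which empirical distributions the projected data can have.

We determine the limiting set exactly at the critical scale $s\log(p/s)/n\to\gamma$, where $s\to\infty$ and $p/s\to\infty$. It consists of the terminal laws of a controlled diffusion, under a cost that depends on $q$. For Gaussian data it is the relative entropy ball of radius $\gamma$ when $q=0$, and the Wasserstein ball of radius $\sqrt{2\gamma}$ when $q=1$. For other data it can be strictly larger.

Every law in the set is approximated by finitely many rounds of marginal screening, in $O(np)$ operations, so there is no statistical–computational gap. As applications, we find the limit of the largest Kolmogorov–Smirnov statistic over sparse directions, and we show that sparse regression codes with a greedy encoder attain the distortion-rate function of general memoryless sources.

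## 1. Introduction

Suppose we observe vectors $X_1,\dots,X_n\in\mathbb R^p$ and, possibly, responses $y_1,\dots,y_n\in\mathbb R$. Projection pursuit (Friedman and Tukey, 1974; Huber, 1985) looks for a unit vector $\theta$ along which the data appear clustered, skewed, or related to the response. When $p$ is large, such a search can succeed on pure noise. To interpret its output, we need to know what noise can produce.

Let $X=[X_1,\dots,X_n]'$. We assume that the entries of $X$ are i.i.d. copies of a variable $\xi$ with

$$E\xi=0,\qquad E\xi^2=1,\qquad Ee^{t\xi}\le e^{Ct^2}\ \text{ for all } t. \tag{1.1}$$

The responses are i.i.d. with law $\mu$ and independent of $X$. A direction $\theta$ produces the empirical law

$$\hat P_\theta=\frac1n\sum_{i=1}^n\delta_{(y_i,\;X_i'\theta)} .$$

When $\mu$ is a point mass we are in the unsupervised problem, and we drop the first coordinate.

A common safeguard is to require $\theta$ to be sparse. Fix $q\in[0,1]$, put $\alpha=1-q/2$, and let

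$$\Theta_q(s)=\Big\{\theta\in\mathbb R^p:\ \|\theta\|=1,\ \sum_{j}|\theta_j|^q\le s^{\alpha}\Big\},\qquad 0^0=0. \tag{1.2}$$

For $q=0$ this means at most $s$ nonzero entries. For $q=1$ it is the usual relaxation $\|\theta\|_1\le\sqrt s$.

Bickel, Kur and Nadler (2018) proved that for Gaussian data all $s$-sparse projections are asymptotically normal if $s\log p=o(n)$. They also proved that unrestricted projections can imitate any distribution if $p/n\to\infty$. We are interested in the range between these extremes, where some non-normal laws occur and others do not. We ask which laws occur, and which of them can be found efficiently.

### 1.1. Iterated screening

Our procedure follows a *plan*, which is fixed in advance and does not depend on $n$, $p$ or the data. A plan consists of:

- a sequence $a\in\ell^2$ with $\|a\|\le1$;
- step lengths $h_1,\dots,h_L>0$ with sum $1-\|a\|^2$;
- bounded continuous functions $v_\ell:\mathbb R^{\ell+1}\to\mathbb R$, $1\le \ell\le L$.

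Let $S_a=\sum_j a_j\xi_j$, where the $\xi_j$ are independent copies of $\xi$. Let $y\sim\mu$ and $Z_1,\dots,Z_L\sim N(0,1)$, with all these variables independent. The *output law* of the plan is the law of $(y,Y)$, where

$$Y=S_a+\sum_{\ell=1}^L\sqrt{h_\ell}\,\big[Z_\ell+v_\ell(y,S_a,Z_1,\dots,Z_{\ell-1})\big]. \tag{1.3}$$

We require $e_\ell=\frac12Ev_\ell^2>0$ for each $\ell$. Put $m=n/\log(p/s)$. The procedure is given in Table 1.

**Table 1.** Iterated screening. Input: $X$, the responses, and a plan. Output: a direction $\hat\theta$.

| Step | Operation |
|---|---|
| 1 | Let $J=\lfloor m^{1/3}\rfloor$. Set $\theta_j=a_j$ for $j\le J$, and $S_i=\sum_{j\le J}a_jX_{ij}$. |
| 2 | Let $N_\ell=\lceil e_\ell m\rceil$. From the other columns, form $\sum_\ell N_\ell$ disjoint sections of size $M=\lfloor (p-J)/\sum_\ell N_\ell\rfloor$. |
| 3 | For $\ell=1,\dots,L$: set $w_i=v_\ell(y_i,S_i,Z_{i1},\dots,Z_{i,\ell-1})$. In each of $N_\ell$ unused sections, select the column having the largest inner product with $w$, and give it the weight $\theta_j=\sqrt{h_\ell/N_\ell}$. Let $V$ be the sum of the selected columns divided by $\sqrt{N_\ell}$, and set $Z_{i\ell}=V_i-w_i$. |
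| 4 | Set all other weights to zero and return $\hat\theta=\theta/\Vert\theta\Vert$. |

Ties are broken by the smallest index, and Steps 2–3 are skipped if $L=0$. Each column enters at most one inner product. The procedure therefore takes $O(np)$ arithmetic operations and $nL$ evaluations of the functions $v_\ell$.

### 1.2. Rationale for the section counts and weights

The following explanation is informal. The best of $M$ columns looks like a fresh noise vector, shifted by $\sqrt{2\log M}$ in the direction of $w$. The normalized sum of $N_\ell$ such columns is shifted by $\sqrt{2N_\ell\log M}$, and $N_\ell$ is chosen to make this equal to $\|w\|$. So each round performs one step of (1.3), and it spends about $m^\alpha h_\ell^{q/2}e_\ell^\alpha$ of the budget in (1.2).

An exhaustive search has more freedom, since it need not select its columns round by round. Counting subsets only bounds the *total* relative entropy created by the largest $k$ coordinates of $\theta$, for each $k$. We show that these cumulative bounds imply the same cost as the round-by-round accounting. The reason is that the weights are decreasing and $e\mapsto e^\alpha$ is concave.

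### 1.3. Connection to earlier work

The null model goes back to Diaconis and Freedman (1984). For Gaussian data, unrestricted $\theta$ and $p\asymp n$, Bickel, Kur and Nadler (2018) gave inner and outer bounds on the feasible laws. Montanari and Zhou (2022) found the Wasserstein radius of the feasible set. They also gave an outer bound in terms of relative entropy and Wasserstein distance, and an inner bound involving the $\chi^2$-divergence. These bounds do not match. Bartl and Mendelson (2023) bounded the deviations of empirical marginals over general sets of directions, up to constant or logarithmic factors.

On the algorithmic side, Montanari and Zhou (2024) and Huang, Sellke and Sun (2026) used stochastic control to describe the laws reached by message passing and by Lipschitz algorithms when $p\asymp n$. The latter paper notes that describing all feasible laws remains open. We solve the sparse version of that problem. The dense version is not addressed here.

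Several ingredients of our argument are borrowed.

- Ranking columns by inner product is marginal screening (Fan and Lv, 2008).
- Selecting one column per section, with unequal weights, comes from sparse regression codes (Venkataramanan, Sarkar and Tatikonda, 2014). Ohayon et al. (2025) use a similar rule to choose the noise in a diffusion sampler.
- The link between drifts and entropy is due to Föllmer (1985). We use it in the form given by Lehec (2013).
- Sorting $\theta$ into blocks, and writing its small entries as a mixture of flat vectors, are devices from compressed sensing (Candès, Romberg and Tao, 2006; Cai and Zhang, 2014).
- The contrast between cumulative and local entropy constraints appears in the continuous random energy model (Addario-Berry and Maillard, 2020).

### 1.4. Summary and contributions

We obtain three things. First, we identify the limit of $\{\hat P_\theta:\theta\in\Theta_q(s)\}$ for every $q\in[0,1]$, every $\mu$ and every $\xi$ satisfying (1.1). To our knowledge, matching inner and outer bounds were not known at the critical scale, even for Gaussian data and $q=0$. Second, we show that a linear-time procedure reaches the whole set. Third, we give closed forms for $q=0$ and $q=1$, which show that the $\ell^1$ relaxation admits much stronger spurious structure than exact sparsity does.

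### 1.5. Content and notations

Section 2 states the results and proves the two main theorems. Section 3 discusses their scope. The remaining proofs are in the appendices.

For vectors, $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are the usual norms. For random variables, $\|\cdot\|_2$ is the $L^2$ norm and $\mathcal L(\cdot)$ is the law. We write $\mathrm{KL}$, $\mathrm{TV}$ and $W_2$ for relative entropy, total variation and the quadratic Wasserstein distance. The standard normal CDF and density are $\Phi$ and $\phi$. Weak convergence is measured by

$$d(P,P')=\sup\Big\{\textstyle\int f\,d(P-P'):\ |f|\le1,\ \mathrm{Lip}(f)\le1\Big\}.$$

Constants $C$ and $c$ do not depend on $n$.

## 2. Main results

### 2.1. The asymptotic model

We fix $q$, $\mu$ and the law of $\xi$. As $n\to\infty$, we assume

$$s\to\infty,\qquad p/s\to\infty,\qquad \frac{s\log(p/s)}{n}\to\gamma\in(0,\infty). \tag{2.1}$$

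Then $s/m\to\gamma$, $m\to\infty$ and $m=o(n)$. For fixed $r>0$ and $k=(r+o(1))m$,

$$\log\binom pk\le k\log(ep/k)=(r+o(1))n. \tag{2.2}$$

### 2.2. The limit set

For $a\in\ell^2$ with $\|a\|\le1$, let $T_a=1-\|a\|^2$. Let $B$ be a standard Brownian motion, with $y$, $S_a$ and $B$ independent. A *control* is a process $(u_t)_{0\le t\le T_a}$ that is progressively measurable for the filtration generated by $(y,S_a)$ and $B$. Its terminal value and its cost are

$$Y=S_a+B_{T_a}+\int_0^{T_a}u_t\,dt,\qquad C_q(u)=\int_0^{T_a}\Big(\tfrac12Eu_t^2\Big)^{\alpha}dt .$$

**Definition 2.1.** $\mathcal F_q(\gamma)$ is the weak closure of the set of laws $\mathcal L(y,Y)$, taken over all $a$ and all controls with $C_q(u)\le\gamma^\alpha$.

Since $2\alpha\ge1$ and $T_a\le1$, the inequalities of Minkowski and Hölder give

$$\Big\|\int u_t\,dt\Big\|_2\le\Big(\int\|u_t\|_2^{2\alpha}dt\Big)^{1/(2\alpha)}=\sqrt2\,C_q(u)^{1/(2\alpha)}. \tag{2.3}$$

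This has two consequences. First, $\mathcal F_q(\gamma)$ is compact. Second, dividing $u$ by a constant close to 1 changes $Y$ little, so

$$\text{if }\ \mathcal L(y,Y_k)\to P\ \text{ and }\ \limsup_k C_q(u_k)\le\gamma^\alpha,\ \text{ then }\ P\in\mathcal F_q(\gamma). \tag{2.4}$$

### 2.3. Main theorems: the feasible laws and how to find them

**Theorem 2.1.** *Suppose (1.1) and (2.1) hold and $0\le q\le1$. Then, in probability,*

$$\sup_{\theta\in\Theta_q(s)}\ \inf_{P\in\mathcal F_q(\gamma)}d(\hat P_\theta,P)\to0\qquad\text{and}\qquad\sup_{P\in\mathcal F_q(\gamma)}\ \inf_{\theta\in\Theta_q(s)}d(\hat P_\theta,P)\to0 .$$

**Theorem 2.2.** *Under the same conditions, fix $P\in\mathcal F_q(\gamma)$ and $\epsilon>0$. There is a plan for which iterated screening returns $\hat\theta\in\Theta_q(s)$ for all large $n$, and $d(\hat P_{\hat\theta},P)\le\epsilon$ with probability tending to 1.*

The next theorem, proved in Appendix B, describes the limit set without controls when $q=0$ or $q=1$. Let $G_a=S_a+\sqrt{T_a}\,Z$, where $Z\sim N(0,1)$ is independent of $(y,S_a)$.

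**Theorem 2.3.**

*(a) $\mathcal F_0(\gamma)$ is the closure of the laws of $(y,S_a+\sqrt{T_a}\,V)$, over all $a$ and all variables $V$ with*
$$E\,\mathrm{KL}\big(\mathcal L(V\mid y,S_a)\,\|\,N(0,1)\big)\le\gamma .$$

*(b) $\mathcal F_1(\gamma)$ is the closure of the laws of $(y,G_a+\zeta)$, over all $a$ and all variables $\zeta$, dependent on $(y,G_a)$ in any way, with $E\zeta^2\le2\gamma$.*

*(c) If $\xi\sim N(0,1)$, it suffices to take $a=0$, for every $q$. In that case*
$$\mathcal F_0(\gamma)=\{P:\ P\text{ has first marginal }\mu,\ \ \mathrm{KL}(P\,\|\,\mu\otimes N(0,1))\le\gamma\},$$
*and, in the unsupervised problem,*
$$\mathcal F_1(\gamma)=\{P:\ W_2(P,N(0,1))\le\sqrt{2\gamma}\}.$$

**Remark.** The choice $a=0$ does not involve $\xi$. Hence Gaussian data have the smallest limit set among all data satisfying (1.1). The inclusion can be strict. For random signs, the two-point law belongs to $\mathcal F_0(\gamma)$ for every $\gamma$, while for Gaussian data it never does.

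### 2.4. Three corollaries and a phase transition

Take Gaussian data, no response, and a target law $G$. Put $\gamma_0(G)=\mathrm{KL}(G\|N(0,1))$ and $\gamma_1(G)=W_2^2(G,N(0,1))/2$. For $q\in\{0,1\}$, the theorems give a sharp transition.

- *The target cannot be imitated.* If $\gamma<\gamma_q(G)$, then with probability tending to 1 all directions in $\Theta_q(s)$ stay at a fixed positive distance from $G$.
- *The target can be imitated in linear time.* If $\gamma\ge\gamma_q(G)$, iterated screening approximates $G$ to any fixed accuracy.

**Table 2.** Critical values of $s\log(p/s)/n$ for Gaussian data.

| Target | $q=0$ | $q=1$ |
|---|---|---|
| $N(\lambda,1)$ | $\lambda^2/2$ | $\lambda^2/2$ |
| $N(0,\sigma^2)$ | $(\sigma^2-1-\log\sigma^2)/2$ | $(\sigma-1)^2/2$ |
| Some law with no mass in $(-1,1)$ | $-\log(2\Phi(-1))\approx1.148$ | $\int_0^1(1-x)^2\phi(x)\,dx\approx0.127$ |
| Two equal point masses at $\pm1$ | $\infty$ | $1-\sqrt{2/\pi}\approx0.202$ |

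The first corollary concerns the Kolmogorov–Smirnov distance $\mathrm{KS}(P)=\sup_t|P((-\infty,t])-\Phi(t)|$. Write $\mathrm{kl}(x',x)$ for the relative entropy between Bernoulli laws with means $x'$ and $x$.

**Corollary 2.1.** *Under (1.1) and (2.1), for every weakly continuous real-valued index $I$, the maximum of $I(\hat P_\theta)$ over $\Theta_q(s)$ converges in probability to the maximum of $I$ over $\mathcal F_q(\gamma)$. For Gaussian data, no response, and $I=\mathrm{KS}$, the limits for $q=0$ and $q=1$ are*

$$\kappa_0(\gamma)=\sup\{x'-x:\ 0<x<x'\le1,\ \mathrm{kl}(x',x)\le\gamma\},$$

$$\kappa_1(\gamma)=\sup\Big\{\Phi(t')-\Phi(t):\ t<t'\le\infty,\ \int_t^{t'}(x-t)^2\phi(x)\,dx\le2\gamma\Big\}.$$

*As $\gamma\to0$, $\kappa_0(\gamma)\sim(\gamma/2)^{1/2}$ and $\kappa_1(\gamma)\sim(3\gamma/\pi)^{1/3}$.*

So the convex relaxation changes the order of the spurious signal from $\gamma^{1/2}$ to $\gamma^{1/3}$.

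The second corollary extends the imitation theorem of Bickel, Kur and Nadler to all data satisfying (1.1), using only $o(n)$ features.

**Corollary 2.2.** *Suppose (1.1) holds and $p/n\to\infty$. For every law $G$ on $\mathbb R$ and every $\epsilon>0$, iterated screening finds a unit vector with $o(n)$ nonzero entries such that $d(\hat P_{\hat\theta},G)\le\epsilon$ with probability tending to 1.*

The third corollary concerns lossy compression. In a sparse regression code, the encoder describes $y_1,\dots,y_n$ by one column from each of $N$ sections of size $M$, at rate $N\log M/n$. The weights are fixed in advance, so the decoder can form $X\theta$. Fix a finite reproduction alphabet and a bounded distortion $\varrho(y,\hat y)$ that is continuous in $y$. Let $D(R)$ be the infimum of $E\varrho(y,\hat y)$ over all test channels with mutual information at most $R$.

**Corollary 2.3.** *Fix $R>0$ and $\epsilon>0$. Suppose (1.1) holds, $M\to\infty$ and $\log M=o(n)$. There are a plan with $a=0$ and a step function $g$ such that Step 3 of Table 1, run with $N_\ell=\lceil e_\ell n/\log M\rceil$, has rate below $R$ for large $n$ and satisfies*

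$$\frac1n\sum_i\varrho\big(y_i,g(X_i'\theta)\big)\le D(R)+\epsilon$$

*with probability tending to 1.*

Earlier analyses of greedy encoders for these codes treat squared error, with the Gaussian distortion-rate function as the benchmark (Venkataramanan, Sarkar and Tatikonda, 2014; Reeves and Venkataramanan, 2026). Other efficient codes, such as polar codes, are already known to attain $D(R)$ for discrete sources.

### 2.5. Analysis of one screening round

The four lemmas in this subsection and the next are proved in Appendix A.

**Lemma 2.1.** *Let $z_1,\dots,z_n\in\mathbb R^k$ be non-random, with empirical law converging to $\pi$. Let $v$ be bounded and continuous, with $e=\frac12\int v^2d\pi>0$, and set $w_i=v(z_i)$. Suppose $N\to\infty$, $M\to\infty$ and $N\log M/n\to e$. From each of $N$ sections of $M$ columns of $X$, select the column having the largest inner product with $w$. Let $V$ be the sum of the selected columns divided by $\sqrt N$. Then the empirical law of $(z_i,V_i-w_i)$ converges in probability to $\pi\otimes N(0,1)$.*

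### 2.6. Post-selection entropy bounds

We place the data for all $n$ on one probability space. The *population law* of $(y,x'\theta^0,\dots,x'\theta^k)$ is its law when the directions are held fixed and $(y,x)$ is a fresh observation.

**Lemma 2.2.** *The following hold on an event of probability one.*

*(i) For every $r>0$ there is a constant $C_r$ such that, for all large $n$, $\|X\theta\|\le C_r\sqrt n\,\|\theta\|$ for all $\theta$ with at most $rm$ nonzero entries.*

*(ii) Fix $k$ and $r$. Let $\theta^0,\dots,\theta^k$ depend on $n$ and on the data in any way. Suppose they have norm at most 1, and the union of their supports has size at most $(r+o(1))m$. Suppose that along a subsequence the empirical law of $(y_i,X_i'\theta^0,\dots,X_i'\theta^k)$ tends to $Q$ and the population law tends to $R$. Then $\mathrm{KL}(Q\|R)\le r$.*

The next lemma handles the many small coordinates that are allowed when $q>0$.

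**Lemma 2.3.** *On the same event, suppose $\|\theta\|_\infty\le\delta/\sqrt m$ and $\|\theta\|_1/\sqrt m\to b$ along a subsequence, where $\delta>0$. Then $\|X\theta\|/\sqrt n$ is bounded along it. Every weak limit of the empirical law of the entries of $X\theta$ is the law of a variable with $L^2$ norm at most $\sqrt2\,b+\sqrt{\delta b}$.*

The last lemma turns entropy bounds into a control. Let $W$ be a random vector with law $R_0$, independent of $B$. Fix $h_1,\dots,h_L>0$ and put $t_\ell=h_1+\dots+h_\ell$ and $t_0=0$. Let

$$R=R_0\otimes N(0,h_1)\otimes\dots\otimes N(0,h_L).$$

For a law $Q$ on the same space, $Q_\ell$ denotes its marginal on the first $\ell+1$ factors.

**Lemma 2.4.** *Suppose $\mathrm{KL}(Q_\ell\|R_\ell)\le r_\ell<\infty$ for $1\le\ell\le L$, and let $\eta>0$. There is a bounded process $u$, progressively measurable for the filtration generated by $W$ and $B$, with the following properties.*

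*(i) The joint law of $W$ and the increments of $B_t+\int_0^tu$ over the intervals $[t_{\ell-1},t_\ell]$ is within $\mathrm{TV}(Q_0,R_0)+\eta$ of $Q$ in total variation.*

*(ii) For each $\ell$, $\ \frac12\int_0^{t_\ell}Eu_t^2\,dt\le r_\ell+\eta$.*

### 2.7. Proofs of the main results

**Proof of Theorem 2.2.**

*Step 1: from a control to a plan.* By Definition 2.1 and (2.3), we may assume that $P=\mathcal L(y,Y)$ for a control with $C_q(u)<\gamma^\alpha$. The middle expression in (2.3) is a norm of $u$. It determines the cost, it bounds the effect of $u$ on $Y$, and it is at most the $L^2(dt\times dP)$ norm.

By dominated convergence, $u$ is a limit of bounded controls in this norm. A bounded control is in turn an $L^2(dt\times dP)$ limit of step processes whose values are bounded continuous functions of $y$, $S_a$ and finitely many past values of $B$. Refine the partition so that it contains all the times involved. Add a small constant, if necessary, so that no step has zero second moment.

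Let $h_\ell$ be the lengths of the intervals and $Z_\ell$ the standardized increments of $B$. On the $\ell$-th interval, write the control as $v_\ell/\sqrt{h_\ell}$. Its terminal value is then (1.3). We have obtained a plan whose output law is within $\epsilon/2$ of $P$, and whose cost is

$$\sum_\ell h_\ell\,(e_\ell/h_\ell)^\alpha=\sum_\ell h_\ell^{q/2}e_\ell^\alpha<\gamma^\alpha. \tag{2.5}$$

*Step 2: running the plan.* We have $M\asymp p/s$, so $N_\ell\log M/n\to e_\ell$. Since $J\to\infty$, the empirical law of $(y_i,S_i)$ converges in probability to $\mathcal L(y,S_a)$.

Suppose the empirical law of $z_i=(y_i,S_i,Z_{i1},\dots,Z_{i,\ell-1})$ converges in probability to $\mathcal L(y,S_a,Z_1,\dots,Z_{\ell-1})$. The columns used in round $\ell$ are independent of the $z_i$. Apply Lemma 2.1 conditionally on the $z_i$, along subsequences on which their empirical law converges almost surely. This gives the same convergence with $\ell$ in place of $\ell-1$.

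Before normalization, $X_i'\theta$ is the continuous function (1.3) of $(y_i,S_i,Z_{i1},\dots,Z_{iL})$. Also $\|\theta\|^2=\sum_{j\le J}a_j^2+\sum_\ell h_\ell\to1$. Hence $\hat P_{\hat\theta}$ converges in probability to the output law of the plan. Finally, $J=o(m^\alpha)$ and

$$\sum_j|\theta_j|^q\le J+\sum_\ell N_\ell^{\alpha}h_\ell^{q/2}=m^\alpha\Big(\sum_\ell h_\ell^{q/2}e_\ell^\alpha+o(1)\Big).$$

By (2.5) and $s/m\to\gamma$, we have $\hat\theta\in\Theta_q(s)$ for large $n$. ∎

**Proof of Theorem 2.1.** For the second claim, apply Theorem 2.2 to each point of a finite $\epsilon$-net of the compact set $\mathcal F_q(\gamma)$.

For the first claim, fix an outcome in the event of Lemma 2.2, and take any sequence $\theta=\theta^{(n)}\in\Theta_q(s)$. It suffices to show that the laws $\hat P_\theta$ are tight and that every subsequential limit $P$ lies in $\mathcal F_q(\gamma)$.

*Step 1: blocks.* Fix $\delta\in(0,1)$ and put $k=\lceil\delta m\rceil$. Order the coordinates of $\theta$ by decreasing magnitude. Write

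$$\theta=\theta^0+\theta^1+\dots+\theta^L+\theta^*,$$

where $\theta^0,\dots,\theta^L$ are the first $L+1$ consecutive blocks of $k$ coordinates.

We choose $L=L(\delta)$ so that $\|\theta^*\|_\infty\le\delta/\sqrt m$ for large $n$. If $q=0$, any $L>\gamma/\delta$ gives $\theta^*=0$. If $q>0$, a large $L$ works because

$$\|\theta^*\|_\infty^q\le \frac{s^\alpha}{Lk}\le\frac{\gamma^\alpha+o(1)}{L\delta}\,m^{-q/2}.$$

It follows that $\|\theta^*\|_1\le(\delta/\sqrt m)^{1-q}s^\alpha=O(\sqrt m)$. Lemmas 2.2(i) and 2.3 now show that the empirical laws of

$$(y_i,X_i'\theta^0,\dots,X_i'\theta^L,X_i'\theta^*)$$

are tight. Hence so are the laws $\hat P_\theta$.

Let $P$ be a subsequential limit of $\hat P_\theta$. Pass to a further subsequence along which the empirical laws above converge to the law of a vector $(y,\Delta_0,\dots,\Delta_L,\Delta_*)$. Then $P=\mathcal L(y,\Delta+\Delta_*)$, where $\Delta=\Delta_0+\dots+\Delta_L$. We may also assume that the $j$-th ordered coordinate of $\theta$ converges to some $a_j$ for each $j$, and that the following limits exist:

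$$h_0=\lim\|\theta^0\|^2-\|a\|^2,\qquad h_\ell=\lim\|\theta^\ell\|^2\ \ (\ell\ge1),\qquad h_*=\lim\|\theta^*\|^2,$$

$$b=\lim\|\theta^*\|_1/\sqrt m,\qquad \tau=\lim m^{-\alpha}\sum_j|\theta^*_j|^q .$$

Then $h_0\ge0$, $h_1\ge\dots\ge h_L$, and $h_0+\dots+h_L+h_*=T_a$. The bound on $\|\theta^*\|_\infty$ and Lemma 2.3 give

$$\tau\le\gamma^\alpha,\qquad h_*\le\delta^{2-q}\tau,\qquad b\le\delta^{1-q}\tau,\qquad\|\Delta_*\|_2\le\sqrt2\,b+\sqrt{\delta b}. \tag{2.6}$$

*Step 2: a control that reproduces the blocks.* The $j$-th ordered coordinate is at most $j^{-1/2}$ in magnitude. Splitting off finitely many leading terms and applying the Lindeberg theorem to the rest, we see that the population law of $(y,x'\theta^0,\dots,x'\theta^L)$ tends to

$$R=R_0\otimes N(0,h_1)\otimes\dots\otimes N(0,h_L),\qquad R_0=\mathcal L(y,S_a+B_{h_0}).$$

Let $Q=\mathcal L(y,\Delta_0,\dots,\Delta_L)$. By Lemma 2.2(ii),

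$$\mathrm{KL}(Q_\ell\|R_\ell)\le(\ell+1)\delta,\qquad0\le\ell\le L. \tag{2.7}$$

If $h_\ell=0$ for some $\ell\ge1$, then $\Delta_\ell=0$ almost surely, and we discard that block. By Pinsker's inequality, $\mathrm{TV}(Q_0,R_0)\le\sqrt{\delta/2}$.

Apply Lemma 2.4 with $\eta=\delta$, with $W=(y,S_a+B_{h_0})$, and with the Brownian motion restarted at time $h_0$. Extend the resulting control by zero on $[0,h_0]$ and on $[T_a-h_*,T_a]$. With $Y'=S_a+B_{T_a-h_*}+\int u_t\,dt$, we get

$$\mathrm{TV}\big(\mathcal L(y,Y'),\mathcal L(y,\Delta)\big)\le2\sqrt\delta. \tag{2.8}$$

*Step 3: the cost of the control.* Let $e_\ell$ be the integral of $\frac12Eu_t^2$ over the interval of block $\ell\ge1$. By (2.7) and Lemma 2.4(ii),

$$\sum_{j=1}^\ell(e_j-\delta)\le2\delta\qquad\text{for every }\ell .$$

Apply Jensen's inequality on each interval, and then bound $e^\alpha$ by its tangent at $\delta$. This gives

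$$C_q(u)\le\sum_{\ell\ge1} h_\ell^{q/2}e_\ell^\alpha\le\delta^\alpha\sum_{\ell\ge1} h_\ell^{q/2}+\alpha\delta^{\alpha-1}\sum_{\ell\ge1} h_\ell^{q/2}(e_\ell-\delta).$$

The weights $h_\ell^{q/2}$ are nonincreasing and lie in $[0,1]$. By summation by parts, the last sum is at most $2\delta$.

For the first sum, note that no entry of block $\ell$ exceeds any entry of block $\ell-1$ in magnitude. Therefore, whenever $\theta^\ell\ne0$,

$$k^\alpha\|\theta^\ell\|^q\le\sum_j|\theta_j^{\ell-1}|^q .$$

Sum over $\ell$, divide by $m^\alpha$, and use (1.2). We obtain $\delta^\alpha\sum_{\ell\ge1} h_\ell^{q/2}\le\gamma^\alpha-\tau$. Altogether,

$$C_q(u)\le\gamma^\alpha-\tau+2\delta^\alpha. \tag{2.9}$$

*Step 4: the case $q<1$.* Let $Y$ be the terminal value of $u$. Then $\|Y-Y'\|_2=\sqrt{h_*}$, and (2.8) gives

$$d\big(P,\mathcal L(y,Y)\big)\le4\sqrt\delta+\sqrt{h_*}+\|\Delta_*\|_2 .$$

By (2.6), the right side tends to 0 as $\delta\to0$. By (2.9) and (2.4), $P\in\mathcal F_q(\gamma)$.

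*Step 5: the case $q=1$.* Here $b=\tau$, and $\Delta_*$ need not be small. By (2.8), we can realize the controlled process and the vector $(y,\Delta,\Delta_*)$ on one space so that the pairs $(y,Y')$ and $(y,\Delta)$ agree on an event $A$ of probability at least $1-2\sqrt\delta$. Put $\zeta=\int u_t\,dt+\Delta_*1_A$. By (2.3), (2.6) and (2.9),

$$\|\zeta\|_2\le\sqrt2\,\big(\sqrt\gamma-\tau+2\sqrt\delta\big)+\sqrt2\,\tau+\sqrt{\delta\tau}=\sqrt{2\gamma}+O(\sqrt\delta).$$

The law of $(y,S_a+B_{T_a}+\zeta)$ is within $4\sqrt\delta+\sqrt{h_*}$ of $P$. Rescale $\zeta$, if necessary, to have norm at most $\sqrt{2\gamma}$, and let $\delta\to0$. Theorem 2.3(b) gives $P\in\mathcal F_1(\gamma)$. ∎

## 3. Connections and extensions

By Hölder's inequality, the sets $\mathcal F_q(\gamma)$ increase with $q$. For Gaussian data, the inclusion $\mathcal F_0(\gamma)\subset\mathcal F_1(\gamma)$ is the transport inequality of Talagrand (1996). The slack in that inequality therefore measures how much less sparsity is needed to imitate a law once the constraint is relaxed. The intermediate values of $q$ give a scale of sets between the two balls.

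The absence of a computational gap relies on the freedom to choose unequal weights. We make no claim about directions whose nonzero entries must all have the same magnitude.

The condition $p/s\to\infty$ is used in two places. It makes the sections large, and it makes the cost of discretizing the weights negligible next to the cost of choosing the support. Both features are lost when $s\asymp p\asymp n$. We also leave open correlated features, projections of dimension two or more, and rates of convergence.

## Appendix A. Proofs of Lemmas 2.1–2.4

We use four published facts.

**(F1)** (Vershynin, 2018, Theorem 4.4.5.) An $n\times k$ matrix of independent copies of $\xi$ has operator norm at most $C(\sqrt n+\sqrt k+t)$ with probability at least $1-2e^{-t^2}$.

**(F2)** (Talagrand, 1996.) For every law $P$ on $\mathbb R$, $W_2^2(P,N(0,1))\le2\,\mathrm{KL}(P\|N(0,1))$.

**(F3)** (Lehec, 2013, Proposition 1.) For an adapted process $u$, the relative entropy of the law of $B+\int u$ with respect to Wiener measure is at most $\frac12E\int u_t^2dt$.

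**(F4)** (Lehec, 2013, Section 2.3.) Let $F$ be a probability density with respect to Wiener measure that depends on finitely many values of the path $\omega$. Suppose $F$ is bounded, bounded away from zero, and Lipschitz with a Lipschitz gradient. Let $F_t$ be its conditional expectation given the path up to time $t$, and write $dF_t=F_t\,u_t(\omega)\,d\omega_t$. Then $u_t$ is bounded and Lipschitz in the path. The equation $\omega=B+\int u(\omega)$ has a unique strong solution, and the law of that solution has density $F$.

### A.1. Proof of Lemma 2.1

Put $\psi(t)=\log Ee^{t\xi}$. As $t\to0$, we have $\psi(t)\sim t^2/2$, $\psi'(t)\sim t$ and $\psi''(t)\to1$. Let $\beta=w/\sqrt N$. Then $\|\beta\|_\infty\to0$ and $\|\beta\|^2=(2+o(1))\log M$.

Let $\nu$ be the law of one column $x\in\mathbb R^n$. For fixed $t\in(0,1]$, define the product measure $\nu_t$ by

$$\frac{d\nu_t}{d\nu}(x)=\exp\Big(t\beta'x-\sum_i\psi(t\beta_i)\Big),\qquad\text{where }\ \sum_i\psi(t\beta_i)=(t^2+o(1))\log M .$$

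Under $\nu_t$, the variable $\beta'x$ has mean $(2t+o(1))\log M$ and variance $O(\log M)$. By Chebyshev's inequality, there is a set $A$ with $\nu_t(A)\ge1/2$ on which $\beta'x=(2t+o(1))\log M$ uniformly. On $A$ we have $d\nu_t/d\nu\le M^{t^2+o(1)}$, so $\nu(A)\ge M^{-t^2-o(1)}$. If $t<1$, a section of $M$ columns therefore meets $A$ with probability tending to 1.

Let $H$ be the law of the selected column. The negative part of $\beta'x$ has $H$-expectation at most $E_\nu|\beta'x|\le\|\beta\|=o(\log M)$. Letting $t\uparrow1$, we conclude that $E_H\,\beta'x\ge(2-o(1))\log M$. A union bound gives $H\le M\nu$, so $\mathrm{KL}(H\|\nu)\le\log M$. Hence

$$\mathrm{KL}(H\|\nu_1)=\mathrm{KL}(H\|\nu)-E_H\,\beta'x+\sum_i\psi(\beta_i)=o(\log M).$$

The sections are independent, so

$$\mathrm{KL}(H^{\otimes N}\|\nu_1^{\otimes N})=o(N\log M)=o(n). \tag{A.1}$$

Under $\nu_1^{\otimes N}$, the $V_i$ are independent. For fixed $\lambda$, uniformly in $i$,

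$$\log Ee^{\lambda V_i}=N\Big[\psi\Big(\frac{w_i+\lambda}{\sqrt N}\Big)-\psi\Big(\frac{w_i}{\sqrt N}\Big)\Big]=\lambda w_i+\frac{\lambda^2}2+o(1).$$

So $V_i-w_i$ converges in law to $N(0,1)$, uniformly in $i$.

Fix a bounded Lipschitz function $f$ and $\epsilon>0$. Let $\mathcal E$ be the event that $n^{-1}\sum_if(z_i,V_i-w_i)$ differs from $\int f\,d(\pi\otimes N(0,1))$ by more than $\epsilon$. Hoeffding's inequality gives $\nu_1^{\otimes N}(\mathcal E)\le e^{-cn}$ for large $n$. By data processing and (A.1),

$$H^{\otimes N}(\mathcal E)\le\frac{\mathrm{KL}(H^{\otimes N}\|\nu_1^{\otimes N})+\log2}{cn}\to0 .$$

This proves the lemma. ∎

### A.2. Proof of Lemma 2.2

For (i), it suffices to treat integer $r$. Apply (F1) with $t^2=(r+1)n$, and take a union bound over supports using (2.2). The failure probability is $e^{-(1-o(1))n}$, so the Borel–Cantelli lemma applies.

For (ii), fix $k$, positive rationals $r'$ and $\eta$, and a bounded Lipschitz function $f$. For a tuple of directions, let $\hat Q$ be the empirical law and $R_n$ the population law. If the tuple is non-random, Markov's inequality gives

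$$P\Big(\int f\,d\hat Q-\log\int e^f\,dR_n\ge r'+\eta\Big)\le e^{-n(r'+\eta)}. \tag{A.2}$$

For each support of size $\lfloor r'm\rfloor$, take a $\rho$-net of the unit ball with at most $(3/\rho)^{r'm}$ points, where $\rho\in(0,1)$ is fixed. By (2.2) and $m=o(n)$, the total number of tuples formed from these nets is at most $e^{(r'+o(1))n}$. Almost surely, for large $n$, the event in (A.2) occurs for none of them.

Now move each direction by at most $\rho$ within its support. By (i), $\int f\,d\hat Q$ changes by at most $C\rho$. So does $\log\int e^fdR_n$, because $f$ is bounded and $E|x'\theta|\le\|\theta\|$. Choose $\rho$ with $2C\rho\le\eta$. Then, for every pair $(Q,R)$ as in the lemma with $r<r'$,

$$\int f\,dQ-\log\int e^f\,dR\le r'+2\eta .$$

Intersect these almost sure events over all $k$, $r'$, $\eta$, and all $f$ in a countable family of bounded Lipschitz functions. Choose the family so that every bounded continuous function is a bounded pointwise limit of its members. The Donsker–Varadhan formula then gives $\mathrm{KL}(Q\|R)\le r$. ∎

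### A.3. Proof of Lemma 2.3

Fix $r>b/\delta$ and put $k=\lceil rm\rceil$. Call a vector *flat* if it has $k$ entries equal to $\pm k^{-1/2}$ and all others zero. The extreme points of the polytope $\{\|x\|_\infty\le1,\ \|x\|_1\le k\}$ are $\sqrt k$ times the flat vectors. So, for large $n$, $\theta$ is $\delta\sqrt{k/m}$ times a convex combination of flat vectors. Lemma 2.2(i) shows that $\|X\theta\|/\sqrt n$ is bounded.

For any sequence of flat vectors $v$, the population law of $x'v$ tends to $N(0,1)$, and the empirical laws of $Xv$ are tight. By Lemma 2.2(ii) and (F2), each of their limits has second moment at most $(1+\sqrt{2r})^2$. Let $[\cdot]_A$ denote entrywise clipping to $[-A,A]$. For fixed $A$, it follows that

$$\limsup_n\ \max_{v\text{ flat}}\ \frac{\|[Xv]_A\|}{\sqrt n}\le1+\sqrt{2r}.$$

Also $\|Xv-[Xv]_A\|_1\le\|Xv\|^2/A\le Cn/A$. By convexity, $X\theta=z+z'$, where

$$\limsup_n\|z\|/\sqrt n\le\delta\sqrt r\,(1+\sqrt{2r}),\qquad\|z'\|_1\le Cn/A .$$

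For any $A'>0$, we have $\|[X\theta]_{A'}\|\le\|z\|+(A'\|z'\|_1)^{1/2}$. Divide by $\sqrt n$. Then let $n\to\infty$, $A\to\infty$, $A'\to\infty$ and $r\downarrow b/\delta$, in this order. The resulting bound is $\sqrt{\delta b}+\sqrt2\,b$. ∎

### A.4. Proof of Lemma 2.4

Let $f(w,x)=dQ/dR$, where $x$ collects the Gaussian coordinates, and let $f_0(w)=dQ_0/dR_0$. For a density $g$, let $g^{(\ell)}$ be its marginal density on the first $\ell+1$ factors. Put $\mathcal H_\ell(g)=\int g^{(\ell)}\log g^{(\ell)}\,dR_\ell$. We modify $f$ in three steps.

First, we correct the law of $W$. Let $\lambda=\min(f_0,1)$ and $g=\lambda f/f_0+1-\lambda$, with $g=1$ where $f_0=0$. For each $w$, $g(w,\cdot)$ is a probability density with respect to the Gaussian factors. Moreover,

$$\int(f-g)_+\,dR\le\int(f_0-\lambda)\,dR_0=\mathrm{TV}(Q_0,R_0).$$

By convexity of entropy, the inequality $\lambda\le f_0$ and the chain rule, $\mathcal H_\ell(g)\le r_\ell$.

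Second, we truncate. Let $g_A=\min(g,A)+c_A(w)$, where $c_A(w)\in[0,1]$ is the Gaussian average of $(g(w,\cdot)-A)_+$. As $A\to\infty$, we have $g_A^{(\ell)}\to g^{(\ell)}$ almost everywhere, and $g_A^{(\ell)}\le g^{(\ell)}+1$. By dominated convergence, $g_A\to g$ in $L^1(R)$ and $\mathcal H_\ell(g_A)\to\mathcal H_\ell(g)$.

Third, we smooth. Let $U_\rho$ be the Ornstein–Uhlenbeck semigroup acting on $x$, and set $\tilde g=(1-\rho)U_\rho g_A+\rho$. Then $\tilde g\to g_A$ in $L^1(R)$ as $\rho\to0$. The semigroup commutes with taking marginals, so Jensen's inequality gives $\mathcal H_\ell(\tilde g)\le\mathcal H_\ell(g_A)$. Choose $A$ and then $\rho$ so that $\tilde g$ is within $\eta$ of $g$ in $L^1(R)$, and $\mathcal H_\ell(\tilde g)\le r_\ell+\eta$ for all $\ell$.

For each $w$, regard $\tilde g(w,\cdot)$ as a function $F$ of the increments of a path. It satisfies the conditions of (F4), with constants that do not depend on $w$. The drift is jointly measurable in $w$ and the path, and Picard iteration shows that the solution is measurable in $w$ as well. Substituting $w=W$ gives a bounded control satisfying (i).

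Along the solution, Itô's formula gives $\log F_t=\int_0^tu\,dB+\frac12\int_0^tu^2$. Since $F_{t_\ell}$ is $\tilde g^{(\ell)}$ evaluated at $W$ and the first $\ell$ increments, taking expectations yields

$$\frac12\int_0^{t_\ell}Eu_t^2\,dt=\mathcal H_\ell(\tilde g)\le r_\ell+\eta .$$

This is (ii). ∎

## Appendix B. Proofs of Theorem 2.3 and the corollaries

### B.1. Proof of Theorem 2.3

Consider (a). The case $T_a=0$ is trivial. Otherwise, given a control with $C_0(u)\le\gamma$, put $V=(B_{T_a}+\int u_t\,dt)/\sqrt{T_a}$. Conditionally on $(y,S_a)$, (F3) and data processing give the required entropy bound. Conversely, given $V$, apply Lemma 2.4 with $L=1$, $W=(y,S_a)$ and $Q=\mathcal L(W,\sqrt{T_a}\,V)$. Here $Q_0=R_0$. Let $\eta\to0$ and use (2.4).

Consider (b). One inclusion follows from (2.3), with $\zeta=\int u_t\,dt$. For the other, we first reduce to the case $T_a>0$. If $Z'$ is an independent standard normal variable and $\rho<1$, then $\rho G_a+\sqrt{1-\rho^2}\,Z'$ has the law of $G_{\rho a}$, and it tends to $G_a$ as $\rho\uparrow1$.

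So assume $T=T_a>0$. In joint law with $(y,G_a)$, we can write $\zeta=F(y,G_a,Z')$ for a measurable function $F$. By approximation in $L^2$, we may assume that $F$ is bounded and continuous and $EF^2<2\gamma$. For small $h>0$, let

$$u_t=h^{-1}F\big(y,\ S_a+B_{T-h},\ B_h/\sqrt h\big)\,1\{T-h\le t\le T\}.$$

As $h\to0$, the vector $(y,\ S_a+B_{T-h},\ B_h/\sqrt h,\ S_a+B_T)$ converges in law to $(y,G_a,Z',G_a)$. Hence $\mathcal L(y,Y)\to\mathcal L(y,G_a+\zeta)$ and $C_1(u)\to(EF^2/2)^{1/2}<\sqrt\gamma$. This proves (b).

Consider (c). If $\xi$ is Gaussian, then $S_a$ can be realized as the value of a Brownian motion at time $\|a\|^2$. Prefixing an interval with zero control reduces every $a$ to $a=0$ at the same cost. The two formulas now follow from the proofs of (a) and (b) with $a=0$. Both sets are closed, because $\mathrm{KL}$ and $W_2$ are weakly lower semicontinuous. ∎

### B.2. Proof of Corollary 2.1

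The first statement follows from Theorem 2.1 and the compactness of $\mathcal F_q(\gamma)$. The index $\mathrm{KS}$ is weakly continuous because $\Phi$ is continuous. Both limit sets are invariant under reflection, so it suffices to maximize $P((-\infty,t])-\Phi(t)$.

Let $q=0$. Suppose $P((-\infty,t])=x'$ and $\Phi(t)=x$. Then $\mathrm{KL}(P\|N(0,1))\ge\mathrm{kl}(x',x)$, with equality when the density ratio is constant on each side of $t$. This gives $\kappa_0$. Its behavior near $\gamma=0$ follows from Pinsker's inequality and $\mathrm{kl}(\frac12+\epsilon,\frac12)\sim2\epsilon^2$.

Let $q=1$. Suppose $P((-\infty,t])=\Phi(t')$ with $t'>t$. The monotone coupling, which is optimal, moves each $x\in(t,t')$ to a point at most $t$. So

$$W_2^2(P,N(0,1))\ge\int_t^{t'}(x-t)^2\phi(x)\,dx,$$

with equality when this mass is moved to $t$ and nothing else moves. This gives $\kappa_1$. Since $x-t\ge\sqrt{2\pi}\,(\Phi(x)-\Phi(t))$, the integral is at least $\frac{2\pi}3(\Phi(t')-\Phi(t))^3$. That bound is asymptotically attained when $t=0$ and $t'\downarrow0$, which gives the last claim. ∎

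### B.3. Proof of Corollary 2.2

Choose $G'$ with $d(G,G')\le\epsilon/2$ and $\gamma>\mathrm{KL}(G'\|N(0,1))$. Discard columns so that $p\le n^2$, and put $s=\lceil\gamma n/\log(p/n)\rceil$. Then $s=o(n)$ and $\log(p/s)\sim\log(p/n)$, so (2.1) holds. By Theorem 2.3(a) with $a=0$, we have $G'\in\mathcal F_0(\gamma)$. Apply Theorem 2.2. ∎

### B.4. Proof of Corollary 2.3

Choose a test channel with mutual information $I(y;\hat y)<R$ and $E\varrho(y,\hat y)<D(R)+\epsilon/2$. The first inequality can be made strict by mixing the channel slightly with one that ignores its input.

We use the quantization map of Gallager (1968). Partition $\mathbb R$ into intervals whose standard normal masses are the probabilities of the values of $\hat y$. Let $g$ send each interval to its value. Given $(y,\hat y)$, draw $Y$ from $N(0,1)$ conditioned on $g(Y)=\hat y$. Then $Y\sim N(0,1)$, and

$$\mathrm{KL}\big(\mathcal L(y,Y)\,\|\,\mu\otimes N(0,1)\big)=I(y;\hat y)<R .$$

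By Lemma 2.4 and Step 1 in the proof of Theorem 2.2 with $q=0$, there are plans with $a=0$ and $\sum_\ell e_\ell<R$ whose output laws converge to $\mathcal L(y,Y)$.

The function $(y,x)\mapsto\varrho(y,g(x))$ is bounded, and it is continuous except at finitely many values of $x$. Those values have probability zero under $\mathcal L(y,Y)$. They also have probability zero under the output law of any of these plans, because the last Gaussian term in (1.3) is independent of the rest. So one of the plans has expected distortion below $D(R)+\epsilon$.

For that plan, the rate tends to $\sum_\ell e_\ell<R$. Lemma 2.1, applied inductively as in Step 2 of the same proof, shows that the empirical distortion converges in probability to the expected distortion. ∎
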